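\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amsthm,amssymb,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\D}{\mathcal D}
\newcommand{\e}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Aggregation-diffusion with nonlocal repulsion]{Aggregation-Diffusion Equations with Nonlocal Repulsion: Radial Symmetry, Uniqueness and Long Time Asymptotics without Convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study equilibria produced by a power-law attraction $|x|^a/a$ and a nonlocal repulsion $-|x|^b/b$ at least as singular as the Newtonian one, with or without degenerate diffusion. For $a<2$ the interaction energy is not convex, and rearrangement increases its repulsive part. We show that for $b+1<a<2$ every compactly supported stationary state is nevertheless radially decreasing, and that it is unique if the diffusion is absent or quadratic. Bounded, compactly supported minimizers, also under a density constraint, are radial for all $b<a<2$. In particular, without diffusion and in dimension $d\ge3$, for all $-d<b\le 2-d$ and $0<a<2$ there is exactly one stationary state of each mass up to translation. It is the only minimizer among measures, and it attracts all bounded dissipative solutions, up to translations, as $t\to\infty$.
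\end{abstract}

\maketitle

\section{Introduction}

Continuum models of swarming and self-assembly describe a density $\rho(t,x)$ of particles which attract each other at long range and repel at short range. The repulsion may be a local pressure or a part of the pair potential. Both choices are contained in
\begin{equation}\label{eq}
\partial_t\rho=\e\Delta\rho^m+\nabla\cdot\big(\rho\,\nabla(W*\rho)\big),\qquad x\in\R^d,\ t\ge0,
\end{equation}
where $\e\ge0$, $m>1$ and
\begin{equation}\label{W}
W=U_a-U_b,\qquad U_\gamma(x)=\frac{|x|^\gamma}{\gamma},\qquad U_0(x)=\log|x|,\qquad -d<b<a .
\end{equation}
If $b\le2-d$, then $-U_b$ is a multiple of the fundamental solution of $(-\Delta)^s$ with $s=(b+d)/2\in(0,1]$. The repulsion is then the Coulomb force or the fractional pressure of Caffarelli and V\'azquez \cite{CV}. Equation \eqref{eq} is formally the Wasserstein gradient flow of
\begin{equation}\label{E}
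\E[\rho]=\frac{\e}{m-1}\int\rho^m\,dx+\frac12\iint W(x-y)\rho(x)\rho(y)\,dx\,dy .
\end{equation}

For local repulsion the equilibria are well understood. Carrillo, Hittmeir, Volzone and Yao \cite{CHVY} proved by continuous Steiner symmetrization that, for a purely attractive kernel, all stationary states are radially decreasing. They deduced convergence to equilibrium for the planar Keller--Segel model with degenerate diffusion. Uniqueness for $m\ge2$ is due to Delgadino, Yan and Yao \cite{DYY}, and related symmetrization arguments apply to steady fluid flows \cite{GPSY,FWZ}. The authors of \cite{CHVY} contrast their theorem with the case of nonlocal repulsion, where weakly singular kernels produce non-radial patterns \cite{KSUB,BCLR}. Does a strongly singular nonlocal repulsion behave like diffusion, so that symmetry, uniqueness and convergence persist?

The available answers rest on convexity. For $2\le a\le4$ the Fourier transform of $W$ is positive away from the origin, and $\E$ is strictly convex once mass and center of mass are fixed. This gives uniqueness and symmetry of minimizers \cite{Lopes,CS,FM}. Positive definiteness also underlies the recent long time results in \cite{CGPS}. For $a<2$ the Fourier transform is negative at low frequencies, and much less is known. Minimizers exist and have compact support \cite{CCP}, and they solve an obstacle problem \cite{CDM}. For $b=2-d$, Fetecau and Huang \cite{FH} characterized the equilibria whose support is assumed to be a ball. For the flocking model with the constraint $\rho\le1$ \cite{BCT,FL1}, Frank and Lieb \cite{FL2} proved that minimizers of large mass are balls when $a>0$ and $b>1-d$. To our knowledge, for $a<2$ radial symmetry has remained open in general even for global minimizers.

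In this work we carry out the program of symmetry, uniqueness and convergence in the nonconvex range $a<2$, for $d\ge2$ and all $b\le2-d$.

Our first main result, Theorem \ref{thm:sym}, says that for $b+1<a<2$ every compactly supported stationary state of \eqref{eq} is radially decreasing. The support may a priori have infinitely many components, each with its own value of the chemical potential. Its compactness is automatic if $a>0$ and either $\e=0$ or $b>1-d$. For bounded, compactly supported minimizers, Theorem \ref{thm:min} gives radial symmetry for all $b<a<2$. This includes the flocking model with $0<a<2$ and any mass.

The proof has two ingredients. First, on functions that are odd about a hyperplane, the attraction is the composition of the repulsion with a third, positive kernel. Inverting the repulsion therefore turns the competition between the two forces into a cooperative problem. Second, instead of moving one plane until it stops, we maximize the difference of the potential over all pairs of mirror points and all admissible planes at once. The unknown constants then play no role. The general framework is the method of moving planes \cite{Serrin,CLO}, with the small-domain idea of \cite{BN} and antisymmetric maximum principles as in \cite{JW}. The view of the Coulomb problem as an equation which holds only where the gradient does not vanish comes from \cite{CaSa}.

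In Section 3 we prove uniqueness when $\e=0$ or $m=2$, by a Perron--Frobenius argument for the derivative of the potential. For local quadratic diffusion in one dimension, an argument of this type for the derivative of the density appears in \cite{BDF}. Section 4 contains our second main result, Theorem \ref{thm:long}. For $\e=0$ and $\max\{0,b+1\}<a<2$, the stationary state exists, is the only minimizer among measures, and attracts every bounded dissipative solution. For $d\ge3$ this is the whole interval $0<a<2$.

Several cases are not settled here. In the strip $b<a\le b+1$ we treat only states with a single Lagrange multiplier. For $a\le0$, and for $\e>0$ with $b\le1-d$, compact support is an assumption. We prove no uniqueness for $\e>0$, $m\ne2$, and no rate of convergence. Finally, our convergence theorem needs $W\to\infty$ at infinity. It does not answer the question, raised in \cite{CHVY}, of mass confinement for Newtonian attraction in $d\ge3$.

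\section{Radial symmetry of stationary states with nonlocal repulsion}

Throughout the paper we assume
\begin{enumerate}
\item[(H1)] $d\ge2$, $\ -d<b\le2-d$, $\ b<a<2$.
\end{enumerate}
Except in Subsections \ref{ss:pre} and \ref{ss:min} we also assume
\begin{enumerate}
\item[(H2)] $a>b+1$.
\end{enumerate}
We put $s=(b+d)/2$, $\alpha=(a-b)/2$ and $\ell=a-2s=2\alpha-d$. We define $\kappa>0$ by $(-\Delta)^s(-U_b)=\kappa\delta_0$. For a density $\rho$ of mass $M$ we write
\[
\psi=W*\rho,\qquad F=-U_\ell*\rho,\qquad \Phi(\rho)=\tfrac{m}{m-1}\rho^{m-1}.
\]
Condition (H2) says that $\nabla U_\ell$ is locally integrable. If $\e=0$ and $s=1$, equilibria jump at the boundary of their support. We call this \emph{case} (N).

\begin{definition}\label{def}
A nonzero $\rho\in L^1_+\cap L^\infty\cap H^{1-s}(\R^d)$ with $(U_a)_+\rho\in L^1$, and with $\rho^m\in H^1_{loc}$ if $\e>0$, is a \textbf{stationary state} of \eqref{eq} if
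\begin{equation}\label{steady}
\e\nabla\rho^m+\rho\,\nabla\psi=0\qquad\text{a.e. in }\R^d .
\end{equation}
\end{definition}

The space $H^{1-s}$ is the one controlled by the entropy dissipation, see Section 4. It ensures that $\nabla\psi\in L^2_{loc}$.

\begin{theorem}\label{thm:sym}
Assume {\rm(H1)--(H2)}, $\e\ge0$ and $m>1$. Every compactly supported stationary state is radially symmetric and non-increasing about its center of mass. If $a>0$, and either $\e=0$ or $b>1-d$, then every stationary state is compactly supported.
\end{theorem}

The strategy is as follows. Let $\lambda_*$ be the last position at which the moving plane inequality holds for $\rho$. Unless this plane passes through the center of mass, the inequality for the convolution $F$ holds up to some $\lambda_0<\lambda_*$. We transfer it, on the same range of planes, from $F$ to $-\psi$, and then from $-\psi$ to $\rho$. This contradicts the definition of $\lambda_*$. We begin with the support and the regularity of stationary states.

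\begin{lemma}\label{lem:supp}
If $a>0$, and either $\e=0$ or $b>1-d$, then stationary states are compactly supported.
\end{lemma}

\begin{proof}
For every Lipschitz vector field $\xi$,
\begin{equation}\label{virial}
\e\int\rho^m\,\nabla\cdot\xi=\frac12\iint(\xi(x)-\xi(y))\cdot(x-y)\big(|x-y|^{a-2}-|x-y|^{b-2}\big)\rho(x)\rho(y).
\end{equation}
For compactly supported $\xi$ this follows from \eqref{steady}; the symmetrization is justified by mollifying $\rho$ in the quadratic term. The general case follows by cutting off $\xi$ and using dominated convergence.

Take $\xi=(|x|-D)_+x/|x|$, which is monotone and $1$-Lipschitz, and put $Y(D)=\int_{|x|>D}\rho$. The left side of \eqref{virial} and the contribution of the pairs with $|x-y|<1$ are $O(Y(D))$. All other pairs contribute nonnegatively. Keep only those with $|x|>2D$ and $y$ in a fixed ball containing half of the mass. This gives $D^aY(2D)\le CY(D)$ for large $D$, so $Y$ decays faster than any power.

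Let $|x_0|=D$ be large and $e=x_0/D$. Splitting $\rho$ at radius $D/4$ and using $\rho\in L^\infty$, we get for $x\in B(x_0,2)$
\begin{equation}\label{far}
e\cdot\nabla U_a*\rho(x)\ge cD^{a-1},\qquad \int_{|x-y|\ge1/2}|x-y|^{b-1}\rho(y)\,dy\le CD^{b-1}.
\end{equation}

Suppose that $\e>0$ and $b>1-d$. Then the second bound holds for the integral over $\R^d$, so $x\cdot\nabla\psi\ge c|x|^a$ for large $|x|$. Since $\nabla\psi$ is locally bounded, \eqref{steady} shows that $\Phi(\rho)$ is locally Lipschitz, with $\e\nabla\Phi(\rho)=-\nabla\psi$ where $\rho>0$. Integrating along rays and using $\rho\in L^\infty$, we see that $\rho$ vanishes outside a ball.

Suppose that $\e=0$. Let $B_k=B(x_0,1+2^{-k})$, $Y_k=\int_{B_k}\rho$ and $\gamma=1+b/d\in(0,1]$. Fix $N>1-b$ with $N\gamma\ge1$. We claim that, for large $D$,
\[
Y_k\le(2^kD)^{-N}\qquad\text{for all }k .
\]
This holds for $k=0,1$; assume it up to $k+1$. Use \eqref{virial} with $\xi=\zeta e$, where $\chi_{B_{k+2}}\le\zeta\le\chi_{B_{k+1}}$ and $|\nabla\zeta|\le2^{k+2}$. The pairs in $B_k\times B_k$ contribute at most $C2^kY_k^{1+\gamma}$ to the repulsive term. For $j<k$, the distance from $B_j\setminus B_{j+1}$ to $B_{k+1}$ is at least $2^{-j-2}$. By \eqref{far},
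\[
cD^{a-1}\int\zeta\rho\le C2^kY_k^{1+\gamma}+C\Big(D^{b-1}+\sum_{j<k}2^{j(1-b)}Y_j\Big)\int\zeta\rho .
\]
The bracket is $o(D^{a-1})$, uniformly in $k$. Hence $Y_{k+2}\le CD^{-a}(2^kD)^{-N}$, which proves the claim. Thus $\rho=0$ in $B(x_0,1)$.
\end{proof}

\begin{lemma}\label{lem:reg}
A compactly supported stationary state has a representative for which $\Omega=\{\rho>0\}$ is open and
\begin{equation}\label{const}
\e\Phi(\rho)+\psi\quad\text{is locally constant in }\Omega .
\end{equation}
Outside case {\rm(N)}, $\rho$ is continuous. In case {\rm(N)}, $\psi\in C^1$, $\Omega$ is the interior of $\{\nabla\psi=0\}$, $F>0$, and there is a constant $\beta_0>0$ such that
\begin{equation}\label{N}
\rho=\beta_0F\chi_\Omega,\qquad \Delta\psi=\kappa\beta_0F\chi_{\R^d\setminus\Omega}.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Case} (N). Here $\Delta\psi=\kappa(\beta_0F-\rho)$ with $\beta_0=(a+d-2)(2-a)/\kappa$, and $0<F\in C^1$. So $\psi\in W^{2,q}_{loc}$ for all $q<\infty$. Let $S=\{\nabla\psi=0\}$. Then $\rho=0$ a.e. off $S$, and $\rho=\beta_0F$ a.e. in $S$. It remains to show that a.e. $x_0\in S$ is interior to $S$.

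Functions in $W^{2,q}_{loc}$ with $q>d$ are twice differentiable a.e., and $D^2\psi=0$ a.e. in $S$. We may therefore assume that $\psi(x)=\psi(x_0)+o(|x-x_0|^2)$. Let $y\notin S$ be close to $x_0$, let $r<1$, and let $c>0$ be a small constant. An interior maximum of $\psi-c|\cdot-y|^2$ in $B(y,r)$ would satisfy $\nabla\psi(x)=2c(x-y)$. It would thus lie outside $S$, where this function is strictly subharmonic. Hence $\max_{\partial B(y,r)}\psi\ge\psi(y)+cr^2$. If such points $y$ accumulated at $x_0$, this would contradict the expansion.

\emph{The other cases.} We first show that $\nabla\psi$ is bounded near $\supp\rho$. This is clear for $s=1$, so let $s<1$. Let $\chi$ be a smooth cutoff equal to $1$ near $\supp\rho$, and put
\[
q=-\chi\,(U_a*\rho),\qquad \tilde\psi=-U_b*\rho-q,\qquad \tilde F=(-\Delta)^sq,\qquad w_i=\partial_i\tilde\psi .
\]
Then $\tilde\psi=\psi$ near $\supp\rho$. We have $q\in C^\gamma_c$ for all $\gamma<a+d$, and $a+d>1+2s$ by (H2). Thus $\nabla\tilde F\in L^\infty$, $w_i\in H^s$, and
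\begin{equation}\label{tilde}
(-\Delta)^s\tilde\psi=\kappa\rho-\tilde F .
\end{equation}
Let $g=\zeta\, w_i(w_i^2+\delta^2)^{-1/2}$ with $0\le\zeta\in C_c^\infty$. We claim that $\langle\partial_i\rho,g\rangle\le0$. If $\e=0$, then $\rho g=0$ and Lemma \ref{lem:kato}(i) applies. If $\e>0$, then for $k>0$
\[
\partial_i(\rho-k)_+=-(\e m)^{-1}\rho^{2-m}w_i\,\chi_{\{\rho>k\}},
\]
and $(\rho-k)_+\to\rho$ in $H^{1-s}$ as $k\to0$. The claim follows. By \eqref{tilde}, $w_i$ satisfies the hypothesis of Lemma \ref{lem:kato}(ii), so it is bounded.

If $\e>0$, the functions $\Phi(\max\{\rho,k\})$ have gradient $-\e^{-1}\chi_{\{\rho>k\}}\nabla\psi$. Letting $k\to0$, we find that $\Phi(\rho)$ is Lipschitz. If $\e=0$ and $s<1/2$, then $\rho$ is continuous by \eqref{tilde}, because $\tilde\psi$ is bounded and Lipschitz. For $\e=0$ and $1/2\le s<1$, continuity is proved in Lemma \ref{lem:cont}. In each case \eqref{const} follows from \eqref{steady}.
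\end{proof}

\subsection{Some preliminaries about potentials in a half-space}\label{ss:pre}
Let $H_\lambda=\{x_1>\lambda\}$, and let $x^\lambda$ be the mirror image of $x$ in $\partial H_\lambda$. For $x,y\in H_\lambda$ and $-d<\gamma<2$, the mean value theorem gives
\begin{equation}\label{kernel}
U_\gamma^\lambda(x,y):=U_\gamma(x-y^\lambda)-U_\gamma(x-y)=2(x_1-\lambda)(y_1-\lambda)\,R^{\gamma-2}>0
\end{equation}
for some $R$ between $|x-y|$ and $|x-y^\lambda|$.

Let $K^r_t$ be the kernel of $e^{-t(-\Delta)^r}$ on $\R^d$, for $0<r\le1$. It is a radially decreasing probability density. For $r<1$ we shall use the classical facts \cite{BG}
\begin{equation}\label{BG}
K_t^r(x)\asymp t\,\big(t^{1/(2r)}+|x|\big)^{-d-2r},\qquad \lim_{t\to0}t^{-1}K^r_t(x)=c|x|^{-d-2r}.
\end{equation}
For $0<r<1+d/2$, let $A_r$ be the operator on $H_\lambda$ with the positive kernel
\[
\frac1{\Gamma(r)}\int_0^\infty t^{r-1}\big(K^1_t(x-y)-K^1_t(x-y^\lambda)\big)\,dt .
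\]
Write the bracket as an integral of the radial derivative of the Gaussian, and integrate in $t$ first. This shows that
\begin{equation}\label{UA}
U^\lambda_\gamma\ \text{ is the kernel of }\ k_\gamma A_{(\gamma+d)/2},\qquad k_\gamma>0,\quad k_b=\kappa .
\end{equation}
The semigroup property of the Dirichlet heat kernel and the Beta integral give $A_rA_{r'}=A_{r+r'}$ for $r+r'<1+d/2$. The assumption $a<2$ is exactly the condition $s+\alpha<1+d/2$.

Let $T_t$ be the semigroup on $H_\lambda$ with kernel $K^s_t(x-y)-K_t^s(x-y^\lambda)$. It is positive and symmetric, and $T_t1\le1$. By subordination, $A_s=\int_0^\infty T_t\,dt$. Therefore, wherever $A_s|g|$ is finite,
\begin{equation}\label{gen}
t^{-1}(1-T_t)A_sg=M_tg,\qquad M_t:=\frac1t\int_0^tT_\tau\,d\tau .
\end{equation}

Now let $\rho\ge0$ be bounded and compactly supported, with center of mass at the origin. On $H_\lambda$ define
\[
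\sigma_\lambda(x)=\rho(x^\lambda)-\rho(x),\qquad f_\lambda(x)=F(x^\lambda)-F(x),\qquad z_\lambda(x)=\psi(x^\lambda)-\psi(x).
\]
A change of variables gives
\begin{equation}\label{odd}
U_\gamma*\rho(x)-U_\gamma*\rho(x^\lambda)=\int_{H_\lambda}U_\gamma^\lambda(x,y)\sigma_\lambda(y)\,dy,\qquad \int_{H_\lambda}(y_1-\lambda)\sigma_\lambda(y)\,dy=M\lambda .
\end{equation}
By \eqref{kernel}, as $|x|\to\infty$ and uniformly for bounded $\lambda$,
\begin{equation}\label{asym}
\int_{H_\lambda}U_\gamma^\lambda(x,y)\sigma_\lambda(y)\,dy=2(x_1-\lambda)|x|^{\gamma-2}\big(M\lambda+O(|x|^{-1})\big).
\end{equation}
From \eqref{UA} and \eqref{odd} we obtain $f_\lambda=k_\ell A_\alpha\sigma_\lambda$ and the basic factorization
\begin{equation}\label{factor}
z_\lambda=\kappa A_s\sigma_\lambda-k_aA_{s+\alpha}\sigma_\lambda=\kappa A_s(\sigma_\lambda-\beta f_\lambda),\qquad \beta=\frac{k_a}{\kappa k_\ell}>0 .
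\end{equation}

\begin{lemma}\label{lem:max}
Suppose that $f_\lambda\ge0$, and that $z_\lambda$ attains a nonnegative maximum over $H_\lambda$ at $x\in H_\lambda$. Then $\limsup_{x'\to x}\sigma_\lambda(x')\ge\beta f_\lambda(x)$.
\end{lemma}

\begin{proof}
Since $T_t1\le1$, we have $(1-T_t)z_\lambda(x)\ge0$. By \eqref{gen} and \eqref{factor}, $M_t(\sigma_\lambda-\beta f_\lambda)(x)\ge0$. The function $\sigma_\lambda-\beta f_\lambda$ is bounded above, $f_\lambda$ is continuous, and the kernel of $M_t$ concentrates at $x$ as $t\to0$.
\end{proof}

If $a<0$, the same formulas hold on $\R^d$ without the reflected terms, and $F>0$. Thus $\psi=\kappa(-\Delta)^{-s}(\rho-\beta F)$. The same proof gives $\limsup_{x'\to x}\rho(x')\ge\beta F(x)$ at a positive maximum point $x$ of $\psi$.

\subsection{Reflection inequalities}
In this subsection $\rho$ is a compactly supported stationary state with center of mass at the origin, represented as in Lemma \ref{lem:reg}.

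\begin{lemma}\label{lem:gap}
Let $\lambda_*>0$, and suppose that $\sigma_\lambda\ge0$ a.e. for all $\lambda\ge\lambda_*$. Then there is $\lambda_0<\lambda_*$ such that
\begin{equation}\label{fpos}
f_\lambda>0\ \text{ in }H_\lambda\qquad\text{for all }\lambda\ge\lambda_0 .
\end{equation}
\end{lemma}

\begin{proof}
For $\lambda\ge\lambda_*$ we have $\sigma_\lambda\not\equiv0$ by \eqref{odd}, so $f_\lambda>0$. By (H2), $F\in C^1$. Hence $h(\lambda,x)=f_\lambda(x)/(x_1-\lambda)$ extends continuously to $x_1\ge\lambda$. By \eqref{kernel} and Fatou's lemma, $h(\lambda_*,\cdot)>0$ also on $\partial H_{\lambda_*}$. By \eqref{asym}, $h(\lambda,x)>0$ for large $|x|$, uniformly for $\lambda$ near $\lambda_*$. The claim follows by compactness.
\end{proof}

\begin{proposition}\label{prop:pot}
If \eqref{fpos} holds, then $z_\lambda\le0$ for all $\lambda\ge\lambda_0$.
\end{proposition}

\begin{proof}
\emph{Step 1: if $a<0$, then $\psi\le0$.} Here $\psi\to0$ at infinity. In case (N) the claim holds because $\psi$ is subharmonic. Otherwise, suppose that $\psi$ has a positive maximum, and take a maximum point $y$ with $y_1$ as large as possible. By the observation after Lemma \ref{lem:max}, $\rho(y)>0$. Move from $y$ in the direction $e_1$ up to the first zero $\tilde y$ of $\rho$. By \eqref{const}, $\psi(\tilde y)=\psi(y)+\e\Phi(\rho(y))\ge\psi(y)$, a contradiction.

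\emph{Step 2: an extremal pair.} Call a pair $(y,x)$ \emph{admissible} if $x-y$ is a nonnegative multiple of $e_1$ and $\lambda:=(x_1+y_1)/2\ge\lambda_0$. On the closed set of admissible pairs consider
\[
\Psi(y,x)=\big(\psi(y)-\psi(x)\big)\,\vartheta(\lambda),\qquad \vartheta(\lambda)=2+\arctan\lambda .
\]
We must show that $\Psi\le0$. We first check that $\limsup\Psi\le0$ at infinity. Let $\lambda_1$ be the largest first coordinate of a point of $\supp\rho$. Up to subsequences there are three cases.
\begin{itemize}
\item $|y|\to\infty$ and $\lambda\ge\lambda_1$. Every point of $\supp\rho$ is at least as close to $y$ as to $x$, and $W$ is radially increasing outside the unit ball. So eventually $\Psi\le0$.
\item $|y|\to\infty$ and $\lambda\le\lambda_1$. Then $z_\lambda(x)\le\kappa A_s\sigma_\lambda(x)=O(|x|^{b-1})$, by \eqref{factor} and \eqref{asym}.
\item $y$ is bounded and $|x|\to\infty$. If $a\ge0$, then $\psi(x)\to\infty$. If $a<0$, then $\psi(x)\to0$ and $\psi(y)\le0$.
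\end{itemize}
Thus, if the proposition fails, $\Psi$ attains a positive maximum at some pair $(y,x)$. Then $x\in H_\lambda$ is a maximum point of $z_\lambda$, and Lemma \ref{lem:max} gives
\begin{equation}\label{spos}
\limsup_{x'\to x}\sigma_\lambda(x')>0 .
\end{equation}

\emph{Step 3: improving the pair.} Suppose that $\rho$ is continuous. Then $\rho(y)>\rho(x)$. Let $\tilde y$ be the first point of the segment from $y$ to $x$ at which $\rho(\tilde y)=\rho(x)$. The segment $[y,\tilde y)$ lies in $\Omega$, so \eqref{const} yields
\[
\psi(\tilde y)=\psi(y)+\e\big(\Phi(\rho(y))-\Phi(\rho(\tilde y))\big)\ge\psi(y).
\]
The pair $(\tilde y,x)$ is admissible and has a strictly larger value of $\lambda$. Hence $\Psi(\tilde y,x)>\Psi(y,x)$, a contradiction.

In case (N), \eqref{spos} implies $y\in\overline\Omega$, so $\nabla\psi(y)=0$. Since $\vartheta'>0$, moving $y$ slightly towards $x$ increases $\Psi$. This is again a contradiction.
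\end{proof}

\begin{proposition}\label{prop:dens}
If \eqref{fpos} holds, then $\sigma_\lambda\ge0$ for all $\lambda\ge\lambda_0$.
\end{proposition}

\begin{proof}
It suffices to consider $x\in\Omega$ with $x_1>\lambda_0$. Let
\[
I=\{\lambda\in[\lambda_0,x_1):\ \text{the segment }[x^\lambda,x]\text{ lies in }\Omega\}.
\]
This is a nonempty interval with right endpoint $x_1$, and it is relatively open in $[\lambda_0,x_1)$. Let $\lambda<x_1$ belong to its closure. We show that $x^\lambda\in\Omega$ and $\sigma_\lambda(x)\ge0$. It follows that $I=[\lambda_0,x_1)$, which proves the proposition.

Suppose that $\rho$ is continuous. By \eqref{const} and Proposition \ref{prop:pot},
\[
\e\big(\Phi(\rho(x^\lambda))-\Phi(\rho(x))\big)=-z_\lambda(x)\ge0 .
\]
If $\e>0$, this gives $\rho(x^\lambda)\ge\rho(x)>0$. If $\e=0$, then $z_\lambda(x)=0$ is the maximum of $z_\lambda$, and Lemma \ref{lem:max} gives the same inequality.

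In case (N) we also have $z_\lambda(x)=0$. Take a ball $B\subset\Omega\cap H_\lambda$ centered at $x$. There $\psi$ is constant, so $z_\lambda$ is subharmonic in $B$ by \eqref{N}. Since $z_\lambda\le0$, it vanishes in $B$. Thus $\psi$ is constant near $x^\lambda$, that is, $x^\lambda\in\Omega$. Finally $\sigma_\lambda(x)=\beta_0f_\lambda(x)>0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:sym}}
The last assertion is Lemma \ref{lem:supp}. Let $\rho$ be compactly supported, with center of mass at the origin, and set
\[
\lambda_*=\inf\{\lambda:\ \sigma_{\lambda'}\ge0\text{ a.e. for all }\lambda'\ge\lambda\}<\infty .
\]
By \eqref{odd}, $\lambda_*\ge0$. By continuity of translations in $L^1$, $\sigma_{\lambda_*}\ge0$. If $\lambda_*>0$, Lemma \ref{lem:gap} and Proposition \ref{prop:dens} contradict the definition of $\lambda_*$. Hence $\lambda_*=0$, and \eqref{odd} forces $\sigma_0=0$. So $\rho$ is even in $x_1$ and non-increasing for $x_1>0$. The direction $e_1$ was arbitrary, and the theorem follows. \qed

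\subsection{A shortcut for minimizers}\label{ss:min}
With a single Lagrange multiplier one can move the plane for the repulsive potential instead of the density. This needs neither (H2) nor continuity of $\rho$.

\begin{theorem}\label{thm:min}
Assume {\rm(H1)}. Let $\rho\ge0$ be nonzero, bounded and compactly supported, and suppose that
\begin{equation}\label{mono}
(\rho(x)-\rho(y))(\psi(x)-\psi(y))\le0\qquad\text{for all $x,y$ outside a null set.}
\end{equation}
Then $\rho$ is radially symmetric about its center of mass.
\end{theorem}

\begin{remark}
Condition \eqref{mono} follows from the Euler--Lagrange relations for minimizers of \eqref{E} with given mass. These read $\e\Phi(\rho)=(C-\psi)_+$ if $\e>0$, and $\psi\ge C$ with equality on $\supp\rho$ if $\e=0$. For $\e=0$ and the constraint $\rho\le h$, they read $\rho=h$ a.e. on $\{\psi<C\}$ and $\rho=0$ a.e. on $\{\psi>C\}$. If $a>0$, then $\psi\to\infty$ and the support is compact. Hence, under {\rm(H1)} with $a>0$, all minimizers of the flocking model are radial, whatever their mass.
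\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:min}]
Put the center of mass at the origin, and let $v_\lambda=A_s\sigma_\lambda$ for $\lambda>0$. This function is continuous in $(\lambda,x)$, and it vanishes on $\partial H_\lambda$ and at infinity. By \eqref{asym} it is positive for large $|x|$, locally uniformly in $\lambda>0$. By \eqref{factor}, $z_\lambda=\kappa v_\lambda-k_aA_\alpha v_\lambda$.

We claim that, if $v_\lambda$ attains a nonpositive minimum in $H_\lambda$, then at some minimum point $x$
\begin{equation}\label{touch}
\kappa v_\lambda(x)\ge k_aA_\alpha v_\lambda(x).
\end{equation}
Choose $x\in H_\lambda$ on the boundary of the set of minimum points. If $z_\lambda(x)<0$, then $\sigma_\lambda\ge0$ a.e. near $x$ by \eqref{mono}. For $s=1$, $v_\lambda$ is then superharmonic, hence constant, near $x$. This contradicts the choice of $x$. For $s<1$ we get $\liminf_{t\to0}M_t\sigma_\lambda(x)\ge0$. On the other hand, by \eqref{gen},
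\[
M_t\sigma_\lambda(x)\le-t^{-1}T_t\big(v_\lambda-v_\lambda(x)\big)(x),
\]
and the right side has a negative upper limit by \eqref{BG} and Fatou's lemma. This proves \eqref{touch}.

For large $\lambda$ we have $\sigma_\lambda\ge0$, so $v_\lambda\ge0$. Let $\lambda_*$ be the infimum of the $\lambda>0$ such that $v_{\lambda'}\ge0$ for all $\lambda'\ge\lambda$, and suppose that $\lambda_*>0$. Then $A_\alpha v_{\lambda_*}>0$, so $v_{\lambda_*}>0$ in $H_{\lambda_*}$ by \eqref{touch}. As $\lambda\uparrow\lambda_*$, the sets $N_\lambda=\{v_\lambda<0\}$ therefore stay in a fixed ball, and their measure tends to zero. If $\delta=\max(v_\lambda)_->0$, then \eqref{touch} gives
\[
\kappa\delta\le k_a\delta\,\sup_{N_\lambda}A_\alpha\chi_{N_\lambda}=o(1)\,\delta .
\]
Thus $v_\lambda\ge0$ for $\lambda$ near $\lambda_*$, a contradiction. Hence $\lambda_*=0$. Repeating the argument in the direction $-e_1$, we find that $U_b*\rho$ is even in $x_1$. So is $\rho$, and the direction was arbitrary.
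\end{proof}

\section{Uniqueness of stationary states}

If $\e=0$ or $m=2$, the relation \eqref{const} is linear in $\rho$, although the radius of the support is unknown. The next argument determines the radius and the profile together.

\begin{theorem}\label{thm:uniq}
Assume {\rm(H1)--(H2)}, and either $\e=0$ or $m=2$. Up to translation, there is at most one compactly supported stationary state of each mass.
\end{theorem}

\begin{proof}
Let $\rho_1,\rho_2$ be two such states. By Theorem \ref{thm:sym} we may assume that they are radially non-increasing, with $\Omega_i=B(0,R_i)$ and $R_1\le R_2$. We work on $H=H_0$.

\emph{Step 1: the differentiated equation.} Let $\varphi_i=-\partial_1\rho_i$, which is a nonnegative finite measure on $H$. Put
\[
P_i=A_s\varphi_i,\qquad w_i=k_aA_\alpha P_i-\kappa P_i=A_sg_i,\qquad g_i=k_aA_\alpha\varphi_i-\kappa\varphi_i .
\]
By \eqref{UA}, a.e. in $H$ we have $\kappa P_i=\partial_1(U_b*\rho_i)$, $k_aA_\alpha P_i=\partial_1(U_a*\rho_i)$ and $w_i=\partial_1(W*\rho_i)$. These derivatives are locally bounded by the proof of Lemma \ref{lem:reg}.

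Let $u$ be $P_i$ or $A_\alpha P_i$. It is the image under $A_s$ of a positive measure. So it is lower semicontinuous, hence finite everywhere, and $T_\tau u\uparrow u$ as $\tau\downarrow0$. Consequently
\begin{equation}\label{fine}
T_\tau|u-u(x)|(x)\to0\quad\text{as }\tau\to0,\qquad\text{for every }x\in H .
\end{equation}
In particular, $w_i$ coincides with any function that is continuous and a.e. equal to it on an open set.

Proposition \ref{prop:pot} applies with every $\lambda_0>0$, so $w_i\ge0$ in $H$. If $\e>0$, then $\varphi_i\in L^\infty$, and $w_i=2\e\varphi_i$ a.e. in $\Omega_i\cap H$. If $\e=0$, then $w_i=0$ in $\Omega_i\cap H$. The measure $\varphi_i$ charges $\partial\Omega_i$ only in case (N), and then $w_i$ vanishes there too.

Fix $t>0$, and let $P=P_1-tP_2$ and $\eta=\varphi_1-t\varphi_2$. We have shown that
\begin{equation}\label{sub}
k_aA_\alpha P-\kappa P=w_1-tw_2\ge2\e\eta\qquad\varphi_2\text{-a.e.}
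\end{equation}
Here and below, terms with the factor $\e$ are omitted when $\e=0$.

\emph{Step 2: a Kato inequality.} We claim that
\begin{equation}\label{kato}
\int_HP_+\,dg_2\le2\e\int_{\{P>0\}}\eta\,\varphi_2 .
\end{equation}
Write $P_+=P_1-Q$ with $Q=\min\{P_1,tP_2\}$. Then $T_\tau Q\le Q$, and $T_\tau Q\to0$ as $\tau\to\infty$. Hence $\tau^{-1}A_s(1-T_\tau)Q=M_\tau Q\le P_1$. The same holds with $P_1$ in place of $Q$. Therefore $n_\tau=\tau^{-1}(1-T_\tau)P_+$ satisfies
\[
A_sn_\tau=M_\tau P_+,\qquad A_s|n_\tau|\le2P_1,\qquad n_\tau\le\chi_{\{P>0\}}M_\tau\eta .
\]
The last inequality follows from $T_\tau P_+\ge(T_\tau P)_+$ and \eqref{gen}. Moreover
\[
\int P_1\,d|g_2|\le\int(k_aA_\alpha P_1+\kappa P_1)\,d\varphi_2<\infty .
\]
So Fubini's theorem and $w_2\ge0$ give
\[
\int M_\tau P_+\,dg_2=\int n_\tau w_2\le\int_{\{P>0\}}(M_\tau\eta)\,w_2 .
\]
As $\tau\to0$, the left side tends to $\int P_+\,dg_2$, by \eqref{fine} and dominated convergence. For the right side, note that
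\[
\int(M_\tau\varphi_i)\,w_2=\int M_\tau w_2\,d\varphi_i\to\int w_2\,d\varphi_i .
\]
If $\e=0$, these limits vanish, because $R_1\le R_2$. If $\e>0$, then also $M_\tau\varphi_i\to\varphi_i$ in $L^1$, hence in $L^1(w_2\,dx)$ by Scheff\'e's lemma. Since $w_2=2\e\varphi_2$ a.e. on $\supp\eta$, we obtain \eqref{kato} in both cases.

\emph{Step 3: conclusion.} Insert the definition of $g_2$ and \eqref{sub} into \eqref{kato}. The terms $\kappa\int P_+\,d\varphi_2$ cancel, and we are left with
\[
\int_HA_\alpha(P_+)\,d\varphi_2\le\int_{\{P>0\}}A_\alpha P\,d\varphi_2 .
\]
The kernel of $A_\alpha$ is strictly positive, so this is impossible if both $P_+$ and $P_-$ are nontrivial. Thus $P_1-tP_2$ has a fixed sign for every $t>0$, which means that $P_1/P_2$ is constant. Then $\varphi_1$ is a multiple of $\varphi_2$, and $\rho_1$ is the same multiple of $\rho_2$. The masses are equal, so $\rho_1=\rho_2$.
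\end{proof}

\section{Long-time asymptotics}

We now consider the purely nonlocal equation, assuming (H1) and
\begin{equation}\label{range}
\e=0,\qquad \max\{0,b+1\}<a<2 .
\end{equation}
Then $W\ge c|x|^a-C$. The energy is therefore bounded below and narrowly lower semicontinuous, and it controls the moment of order $a$ about a suitable point. We write $\D[\rho]=\int\rho\,|\nabla W*\rho|^2$.

\subsection{Global solutions of the Cauchy problem}

\begin{definition}
A \textbf{bounded dissipative solution} is a narrowly continuous curve of densities of mass $M$ which solves \eqref{eq} in the sense of distributions and satisfies, for some $C$ and all $t\ge0$,
\begin{gather}
\|\rho(t)\|_{L^\infty}+\int_t^{t+1}\|\rho(\tau)\|_{H^{1-s}}^2\,d\tau\le C,\label{bounds}\\
\E[\rho(t)]+\int_0^t\D[\rho(\tau)]\,d\tau\le\E[\rho(0)]<\infty .\label{EI}
\end{gather}
\end{definition}

\begin{proposition}\label{prop:ex}
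Every $\rho_0\in L^1_+\cap L^\infty$ with finite second moment is the initial value of a bounded dissipative solution. For $t\ge1$, the constant in \eqref{bounds} depends only on $M$ and on an upper bound for $\E[\rho_0]$.
\end{proposition}

\begin{proof}
Approximate $\rho_0$ in $L^1((1+|x|^2)dx)$ by uniformly bounded densities $\rho_0^\delta\in C_c^\infty$ of mass $M$. If $s<1$, replace $-U_b$ by the kernel with symbol $\kappa\,\omega_\delta(\xi)|\xi|^{-2}$, where
\[
\omega_\delta(\xi)=\delta^{-1}\big(1-e^{-\delta|\xi|^{2-2s}}\big)\le|\xi|^{2-2s},\qquad 0<\delta\le1 .
\]
If $s=1$, keep $-U_b$ and set $\omega_\delta=1$. The resulting potential is a multiple of the Newtonian kernel plus a less singular kernel whose gradient grows at most linearly. The standard particle-trajectory construction \cite{BLL,FH} gives a classical, compactly supported solution $\rho^\delta$, which exists as long as $h(t)=\|\rho^\delta(t)\|_{L^\infty}$ stays finite.

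Along trajectories,
\[
\frac{d}{dt}\rho^\delta=\rho^\delta\big(\Delta U_a*\rho^\delta-\kappa\,\omega_\delta(D)\rho^\delta\big).
\]
For $s<1$ we have $\omega_\delta(D)\rho=\delta^{-1}(\rho-K^{1-s}_\delta*\rho)$. Using \eqref{BG} for $|x|\ge1$, we get $\omega_\delta(D)\rho^\delta\ge ch-CM$ at a maximum point, uniformly in $\delta$. For $s=1$ this is trivial. Also $\Delta U_a*\rho^\delta\le\theta h+C_\theta M$ for every $\theta>0$. Hence $h'\le h(C-ch)$. The solution is thus global, with $h\le\max\{h(0),C\}$ and $h\le C(1+1/t)$.

The regularized energy is dissipated, and it bounds $\iint|x-y|^a\rho^\delta\rho^\delta$. Together with the bound on $h$, this bounds $|\int\rho^\delta\log\rho^\delta|$. Since
\[
\frac d{dt}\int\rho^\delta\log\rho^\delta=\int\rho^\delta\,\Delta U_a*\rho^\delta-\kappa\int\rho^\delta\,\omega_\delta(D)\rho^\delta,
\]
we obtain $\int_t^{t+1}\!\int\omega_\delta|\widehat{\rho^\delta}|^2\le C$, with the stated dependence of the constant.

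By the bound on the dissipation, the curves $\rho^\delta$ are equicontinuous in the $2$-Wasserstein distance. A subsequence converges narrowly for every $t$, and weakly-$*$ in $L^\infty$. The velocity fields converge strongly in $L^2_{loc}$ of space-time. Indeed, the attractive part and the frequencies $|\xi|\le R$ of the repulsive part converge pointwise and locally boundedly. The remaining frequencies are $O(R^{-s})$ in $L^2$, because $\omega_\delta^2|\xi|^{-2}\le\omega_\delta|\xi|^{-2s}$. So the limit solves \eqref{eq}, and \eqref{bounds}--\eqref{EI} follow by lower semicontinuity.
\end{proof}

\subsection{Long-time behavior of solutions}

\begin{theorem}\label{thm:long}
Assume {\rm(H1)} and \eqref{range}, and let $M>0$.
\begin{enumerate}[\rm(a)]
\item There is exactly one stationary state $\rho_M$ of mass $M$ up to translation. It is compactly supported and, once centered at the origin, radially non-increasing.
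\item The translates of $\rho_M$ are the only minimizers of $\E$ among nonnegative measures of mass $M$.
\item For every bounded dissipative solution of mass $M$ there are points $x(t)$ such that $\rho(t,\cdot+x(t))\to\rho_M$ narrowly as $t\to\infty$. If $a>1$, one can take for $x(t)$ the center of mass of $\rho(0)$.
\end{enumerate}
\end{theorem}

\begin{proof}
We start with a compactness statement. Let $\rho_n$ have mass $M$, be bounded in $L^\infty\cap H^{1-s}$, and satisfy $\E[\rho_n]\le C$ and $\D[\rho_n]\to0$. After translations the moments of order $a$ are bounded, so a subsequence converges narrowly to a density $\bar\rho$ of mass $M$. Splitting frequencies as above, $\nabla W*\rho_n\to\nabla W*\bar\rho$ in $L^2_{loc}$. Since
\[
\int\rho_n|\nabla W*\rho_n|\le(M\D[\rho_n])^{1/2}\to0,
\]
the limit $\bar\rho$ is a stationary state.

Now let $\rho$ be a bounded dissipative solution and let $t_n\to\infty$. By \eqref{bounds}--\eqref{EI} there are $\tau_n\in[t_n,t_n+1]$ such that $\rho(\tau_n)$ satisfies these hypotheses. For every bounded Lipschitz function $\phi$,
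\begin{equation}\label{slow}
\Big|\int\phi\,\big(\rho(\tau_n)-\rho(t_n)\big)\Big|\le\|\nabla\phi\|_{L^\infty}\Big(M(\tau_n-t_n)\int_{t_n}^{\tau_n}\D[\rho]\Big)^{1/2}\to0 .
\end{equation}
So a subsequence of translates of $\rho(t_n)$ converges to a stationary state. Together with Proposition \ref{prop:ex}, this proves that stationary states exist. Theorems \ref{thm:sym} and \ref{thm:uniq} then give (a), and the first part of (c) follows.

Let $a>1$. Test the equation with $x_i\chi(x/R)$, where $\chi$ is a smooth cutoff, and symmetrize as in \eqref{virial}. Letting $R\to\infty$ shows that the center of mass is conserved. The bound on the moment of order $a$ lets it pass to the limit. This completes (c).

For (b), let $\mu$ be a measure of mass $M$ and finite energy. Truncation, normalization and mollification give bounded, compactly supported densities $\rho_{0,n}\to\mu$ with $\limsup\E[\rho_{0,n}]\le\E[\mu]$. Here we use that radial mollification does not increase the repulsive energy. Let $\rho_n$ be the solutions given by Proposition \ref{prop:ex}. By (c), \eqref{EI} and lower semicontinuity, $\E[\rho_M]\le\E[\rho_{0,n}]$. Thus $\rho_M$ is a minimizer.

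If $\mu$ is also a minimizer, then $\int_0^\infty\D[\rho_n]\to0$. The bounds \eqref{bounds} for $t\ge1$ are uniform in $n$, so the compactness statement applies to $\rho_n(\tau_n)$ for suitable $\tau_n\in[1,2]$. By \eqref{slow} with $t_n=0$, $\rho_n(\tau_n)\to\mu$. Hence $\mu$ is a translate of $\rho_M$.
\end{proof}

\appendix
\section{Two regularity lemmas}

\begin{lemma}\label{lem:kato}
Let $0<r<1$.
\begin{enumerate}[\rm(i)]
\item If $f\in H^{1-r}$, $g\in H^r$ and $fg=0$ a.e., then $\langle\partial_if,g\rangle=0$.
\item Let $u\in H^r$, and suppose that
\[
\big\langle(-\Delta)^ru,\ \zeta\, u(u^2+\delta^2)^{-1/2}\big\rangle\le C\int\zeta\qquad\text{for all }\delta>0,\ 0\le\zeta\in C_c^\infty .
\]
Then $K^r_t*|u|+Ct$ is non-decreasing in $t$. Its limit as $t\to0$ is a bounded, upper semicontinuous representative of $|u|$, and $|u|\le K^r_t*|u|+Ct$.
\end{enumerate}
\end{lemma}

\begin{proof}
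(i) Splitting into positive and negative parts, we may assume that $f,g\ge0$. The function $h\mapsto\int f(x+h)g(x)\,dx$ is $C^1$, because $|\xi|\hat f\hat g\in L^1$. It has a minimum at $h=0$, so its gradient vanishes there.

(ii) Let $j(u)=(u^2+\delta^2)^{1/2}-\delta$. By convexity of $j$ and the double integral formula for the quadratic form,
\[
\langle(-\Delta)^rj(u),\zeta\rangle\le\langle(-\Delta)^ru,\zeta j'(u)\rangle .
\]
Letting $\delta\to0$ gives $(-\Delta)^r|u|\le C$, hence $\partial_t(K^r_t*|u|)\ge-C$. Finally, $K_t^r*|u|$ is bounded and continuous.
\end{proof}

\begin{lemma}\label{lem:cont}
Assume {\rm(H1)--(H2)}, $\e=0$ and $1/2\le s<1$. Then compactly supported stationary states are continuous.
\end{lemma}

\begin{proof}
We use the notation of the proof of Lemma \ref{lem:reg}. The function $u=\sum_i|w_i|$ is bounded and vanishes a.e. on $\{\rho>0\}$. By Lemma \ref{lem:kato}(ii),
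\begin{equation}\label{mv}
u\le K^s_t*u+Ct .
\end{equation}
Moreover $\kappa(-\Delta)^{1-s}\rho=-\sum_i\partial_iw_i-\Delta q$, and $\Delta q$ is bounded because $a+d>1+2s\ge2$. By Lemma \ref{lem:kato}(i), $\partial_iw_i$ annihilates $\zeta\rho(\rho^2+\delta^2)^{-1/2}$. So Lemma \ref{lem:kato}(ii) applies to $\rho$ with $r=1-s$, and we take its upper semicontinuous representative. It is continuous where it vanishes.

Let $\theta=\rho(x_0)>0$. Upper semicontinuity, the inequality $\theta\le K_t^{1-s}*\rho(x_0)+Ct$ and \eqref{BG} show that $x_0$ is a Lebesgue point of $\rho$ with value $\theta$. Fix a mollifier $\phi$ which is supported in $B(0,2)$ and positive on $\overline{B(0,1)}$. Put $\phi_r=r^{-d}\phi(\cdot/r)$ and $\rho_r=\phi_r*\rho$. Given a small $\delta>0$, choose $r_0<1$ such that
\[
\rho\le(1+\delta)\theta\ \text{ in }B(x_0,3r_0),\qquad \rho_r(x_0)\ge(1-\delta/4)\theta\ \text{ for }r\le r_0 .
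\]
Let $r_1<r_0$, to be chosen. For $x$ close enough to $x_0$ we have $\rho_r(x)\ge(1-\delta/2)\theta$ for all $r\in[r_1,r_0]$. We claim that $\rho_r(x)>(1-\delta)\theta$ for all $r<r_1$.

If not, let $r_*<r_1$ be the largest radius at which equality holds. The two bounds on $\rho$ and $\rho_r(x)$ imply
\[
|\{u>0\}\cap B(x,r)|\le|\{\rho=0\}\cap B(x,r)|\le C\delta r^d\qquad\text{for }r_*\le r\le r_0 .
\]
Fix $\gamma\in(2s-1,2s)$ and put $\Lambda=\sup_{r_*\le r\le r_0}r^{-\gamma}\|u\|_{L^\infty(B(x,r))}$. Apply \eqref{mv} in $B(x,r)$ with $t=r^{2s}$. Using \eqref{BG} and summing over dyadic annuli, we get
\[
\|u\|_{L^\infty(B(x,r))}\le C\delta\Lambda r^\gamma+C(r_0)r^{2s}.
\]
For small $\delta$ this gives $\Lambda\le C(r_0)$. Hence $u(y)\le C(r_0)(r_*+|y-x|)^\gamma$ a.e., with a constant independent of $r_1$ and $x$.

Now $\partial_r\phi_r=-\nabla\cdot V_r$, where $V_r(y)=(y/r)\phi_r(y)$ satisfies $|(-\Delta)^sV_r(y)|\le C(r+|y|)^{-d-2s}$. By \eqref{tilde}, for $r_*\le r\le r_1$,
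\[
\kappa|\partial_r\rho_r(x)|\le|V_r*\nabla\tilde F(x)|+|((-\Delta)^sV_r)*\nabla\tilde\psi(x)|\le C(r_0)\,r^{\gamma-2s}.
\]
Therefore
\[
\delta\theta/2\le\rho_{r_1}(x)-\rho_{r_*}(x)\le C(r_0)\,r_1^{1+\gamma-2s},
\]
which is false for small $r_1$. This proves the claim, so $\rho\ge(1-\delta)\theta$ near $x_0$. Since $\delta$ was arbitrary, $\rho$ is continuous at $x_0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BCLR} {\sc D. Balagu\'e, J. A. Carrillo, T. Laurent, G. Raoul.} {\em Dimensionality of local minimizers of the interaction energy.} Arch. Ration. Mech. Anal. {\bf209} (2013), 1055--1088.

\bibitem{BN} {\sc H. Berestycki, L. Nirenberg.} {\em On the method of moving planes and the sliding method.} Bol. Soc. Brasil. Mat. {\bf22} (1991), 1--37.

\bibitem{BLL} {\sc A. L. Bertozzi, T. Laurent, F. L\'eger.} {\em Aggregation and spreading via the Newtonian potential: the dynamics of patch solutions.} Math. Models Methods Appl. Sci. {\bf22} (2012), 1140005.

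\bibitem{BG} {\sc R. M. Blumenthal, R. K. Getoor.} {\em Some theorems on stable processes.} Trans. Amer. Math. Soc. {\bf95} (1960), 263--273.

\bibitem{BCT} {\sc A. Burchard, R. Choksi, I. Topaloglu.} {\em Nonlocal shape optimization via interactions of attractive and repulsive potentials.} Indiana Univ. Math. J. {\bf67} (2018), 375--395.

\bibitem{BDF} {\sc M. Burger, M. Di Francesco, M. Franek.} {\em Stationary states of quadratic diffusion equations with long-range attraction.} Commun. Math. Sci. {\bf11} (2013), 709--738.

\bibitem{CaSa} {\sc L. Caffarelli, J. Salazar.} {\em Solutions of fully nonlinear elliptic equations with patches of zero gradient: existence, regularity and convexity of level curves.} Trans. Amer. Math. Soc. {\bf354} (2002), 3095--3115.

\bibitem{CV} {\sc L. Caffarelli, J. L. V\'azquez.} {\em Nonlinear porous medium flow with fractional potential pressure.} Arch. Ration. Mech. Anal. {\bf202} (2011), 537--565.

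\bibitem{CCP} {\sc J. A. Ca\~nizo, J. A. Carrillo, F. S. Patacchini.} {\em Existence of compactly supported global minimisers for the interaction energy.} Arch. Ration. Mech. Anal. {\bf217} (2015), 1197--1217.

\bibitem{CDM} {\sc J. A. Carrillo, M. G. Delgadino, A. Mellet.} {\em Regularity of local minimizers of the interaction energy via obstacle problems.} Comm. Math. Phys. {\bf343} (2016), 747--781.

\bibitem{CGPS} {\sc J. A. Carrillo, R. Guimar\~aes, D. Padilla-Garza, R. Shu.} {\em A variational approach to an anisotropic nonlocal porous medium equation with drift.} arXiv:2611.24677.

\bibitem{CHVY} {\sc J. A. Carrillo, S. Hittmeir, B. Volzone, Y. Yao.} {\em Nonlinear aggregation-diffusion equations: radial symmetry and long time asymptotics.} Invent. Math. {\bf218} (2019), 889--977.

\bibitem{CS} {\sc J. A. Carrillo, R. Shu.} {\em From radial symmetry to fractal behavior of aggregation equilibria for repulsive-attractive potentials.} Calc. Var. Partial Differential Equations {\bf62} (2023), Paper No. 28.

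\bibitem{CLO} {\sc W. Chen, C. Li, B. Ou.} {\em Classification of solutions for an integral equation.} Comm. Pure Appl. Math. {\bf59} (2006), 330--343.

\bibitem{DYY} {\sc M. G. Delgadino, X. Yan, Y. Yao.} {\em Uniqueness and nonuniqueness of steady states of aggregation-diffusion equations.} Comm. Pure Appl. Math. {\bf75} (2022), 3--59.

\bibitem{FWZ} {\sc B. Fan, Y. Wang, W. Zhan.} {\em Remarks on radial symmetry of stationary and uniformly-rotating solutions for the 2D Euler equation.} arXiv:2506.05034.

\bibitem{FH} {\sc R. C. Fetecau, Y. Huang.} {\em Equilibria of biological aggregations with nonlocal repulsive-attractive interactions.} Phys. D {\bf260} (2013), 49--64.

\bibitem{FL1} {\sc R. L. Frank, E. H. Lieb.} {\em A ``liquid-solid'' phase transition in a simple model for swarming, based on the ``no flat-spots'' theorem for subharmonic functions.} Indiana Univ. Math. J. {\bf67} (2018), 1547--1569.

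\bibitem{FL2} {\sc R. L. Frank, E. H. Lieb.} {\em Proof of spherical flocking based on quantitative rearrangement inequalities.} Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) {\bf22} (2021), 1241--1263.

\bibitem{FM} {\sc R. L. Frank, R. W. Matzke.} {\em Minimizers for an aggregation model with attractive-repulsive interaction.} Arch. Ration. Mech. Anal. {\bf249} (2025).

\bibitem{GPSY} {\sc J. G\'omez-Serrano, J. Park, J. Shi, Y. Yao.} {\em Symmetry in stationary and uniformly rotating solutions of active scalar equations.} Duke Math. J. {\bf170} (2021), 2957--3038.

\bibitem{JW} {\sc S. Jarohs, T. Weth.} {\em Symmetry via antisymmetric maximum principles in nonlocal problems of variable order.} Ann. Mat. Pura Appl. {\bf195} (2016), 273--291.

\bibitem{KSUB} {\sc T. Kolokolnikov, H. Sun, D. Uminsky, A. L. Bertozzi.} {\em Stability of ring patterns arising from two-dimensional particle interactions.} Phys. Rev. E {\bf84} (2011), 015203.

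\bibitem{Lopes} {\sc O. Lopes.} {\em Uniqueness and radial symmetry of minimizers for a nonlocal variational problem.} Commun. Pure Appl. Anal. {\bf18} (2019), 2265--2282.

\bibitem{Serrin} {\sc J. Serrin.} {\em A symmetry problem in potential theory.} Arch. Ration. Mech. Anal. {\bf43} (1971), 304--318.

\end{thebibliography}
\end{document}
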